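\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\usepackage{cleveref}
\usepackage{mathrsfs}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\BCZ}{\operatorname{BCZ}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\slope}{\operatorname{slope}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\title{The Joinings of the Boca-Cobeli-Zaharescu Map Analogues for the Hecke Triangle Groups $G_q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

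\begin{abstract}
The Boca-Cobeli-Zaharescu (BCZ) map generates the Farey sequence, and is a first return map of the horocycle flow. D. Taha constructed an analogue $\BCZ_q$ for every Hecke triangle group $G_q$. The classical map $\BCZ_3$ was recently shown to be mixing, while for $q \geq 4$ only weak mixing was known. We determine all the joinings of these maps (\cref{thm:hecke}): each $\BCZ_q$ is mixing and has minimal self-joinings of all orders, and the maps for different $q$ are disjoint. This is a case of a classification that holds for every non-uniform lattice in $\SL(2,\RR)$ (\cref{thm:main}), and it is new even for $q=3$. As applications, we obtain the joint equidistribution of the $G_q$-Farey sequences for distinct $q$, and the M\"obius disjointness of $\BCZ_q$ at every point.
\end{abstract}

\section{Introduction}

List the reduced fractions of $[0,1]$ with denominator at most $Q$ in increasing order, and let $q_1,q_2,q_3$ be three successive denominators. Then $(q_2/Q,q_3/Q)$ is the image of $(q_1/Q,q_2/Q)$ under
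\[
(a,b)\mapsto\left(b,\,-a+\left\lfloor\frac{1+a}{b}\right\rfloor b\right),
\]
an area preserving map of the triangle $\{0<a,b\le1,\ a+b>1\}$ introduced by F. Boca, C. Cobeli, and A. Zaharescu \cite{BCZ}. J. Athreya and Y. Cheung \cite{AC} recognized this BCZ map as a first return map of the horocycle flow on $\SL(2,\RR)/\SL(2,\ZZ)$. They deduced that it is ergodic with zero entropy, and asked whether it is mixing.

For $q\geq3$, the Hecke triangle group $G_q$ is generated by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&\lambda_q\\0&1\end{smallmatrix}\right)$, where $\lambda_q=2\cos(\pi/q)$. D. Taha \cite{Taha} computed the map $\BCZ_q$ on
\[
\mathscr{T}^q=\{(a,b)\mid 0<a\le1,\ 1-\lambda_qa<b\le1\}
\]
that enumerates the vectors of $\Lambda_q=G_q(1,0)^T$ in a vertical strip by slope. He showed that it is a return map of the horocycle flow on $\SL(2,\RR)/G_q$, and that these enumerations equidistribute for the normalized Lebesgue measure $m_q$. The classical map is $\BCZ_3$.

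Mixing does not pass from a flow to its return maps, and progress on it is recent. Y. Cheung and A. Quas \cite{CQ} proved that $\BCZ_3$ is weakly mixing, and A. Artiles \cite{Art} extended this to lattice surfaces. In October 2026, A. Artiles, A. Best, and M. Bordignon \cite{ABB} proved that $\BCZ_3$ is mixing. With the solution of Rokhlin's problem announced in \cite{OAI}, which we do not use, this gives mixing of all orders for $q=3$. We know of no earlier result beyond weak mixing for $q\ge4$, and of no description of the joinings for any $q$.

Here we find every invariant measure of a product $\BCZ_{q_1}\times\dots\times\BCZ_{q_k}$ whose marginals are the $m_{q_i}$. The answer is the smallest possible one.
\begin{enumerate}
\item Every $\BCZ_q$ is mixing of all orders.
\item Every $\BCZ_q$ has \emph{minimal self-joinings} of all orders in the sense of D. Rudolph \cite{Rud}: in an ergodic self-joining, coordinates are either related by a power of the map or independent. In particular, $\BCZ_q$ has no non-trivial factors, and commutes only with its powers.
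\item The maps $\BCZ_q$, $q\geq3$, are mutually disjoint. In particular, no two are isomorphic.
\end{enumerate}
The proofs apply to all non-uniform lattices, and so to all lattice surfaces. They do not provide a rate of mixing or the spectral type, and we leave those questions open.

The maps are more rigid than the flows they come from. The horocycle flow for $G_3$ has infinitely many self-joinings arising from Hecke correspondences, and the flows for the commensurable groups $G_3$, $G_4$, $G_6$ are not disjoint. None of these joinings survives.

Our model is the work of M. Ratner on joinings of horocycle flows and of their time changes \cite{Ra83,Ra86,Ra87}. Those theorems assume a regular time change that is bounded above and below, whereas ours is concentrated on a hypersurface. Two nearby BCZ orbits fall out of step by jumps, which occur when a vector lands in a thin window, and the jumps may be late or clustered. The main new step, \cref{prop:companions}, replaces Ratner's controlled drift of one pair of orbits by a comparison of many orbits at once.

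\subsection{Organization}

\begin{itemize}
\item In \cref{sec:windows}, we define the BCZ map of a general lattice, and prove an ergodic theorem with a rate (\cref{lem:rate}) and a variance bound for thin windows (\cref{lem:windows}).
\item In \cref{sec:mixing}, we prove mixing (\cref{thm:mixing}). The two ingredients are those that \cite{CQ} and \cite{ABB} use for $q=3$: a small window can hold exactly one vector, and a large one is rarely empty.
\item In \cref{sec:joinings}, we classify the joinings (\cref{thm:main,thm:hecke}).
\item In \cref{sec:applications}, we draw consequences for the maps $\BCZ_q$ and for the statistics of $\Lambda_q$.
\end{itemize}

\subsection{Notation}

We write $G=\SL(2,\RR)$, and
\[
h_t=\begin{pmatrix}1&0\\-t&1\end{pmatrix},\qquad g_{a,b}=\begin{pmatrix}a&b\\0&a^{-1}\end{pmatrix},\qquad s_r=g_{r,0},\qquad D_\ell=s_{\sqrt\ell}.
\]
Thus $D_\ell h_tD_\ell^{-1}=h_{t/\ell}$ and $D_\ell g_{a,b}D_\ell^{-1}=g_{a,\ell b}$. Let $P=\{g_{a,b}\mid a>0\}$. Each element of $G$ near $\Id$ is uniquely of the form $h_tp$, with $t$ small and $p\in P$ near $\Id$.

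The vector $(a,at)^T$, $a>0$, has \emph{width} $a$ and \emph{slope} $t$. When $\alpha+ut>0$, we have
\begin{equation}\label{eq:shear}
h_{t'}\,g_{\alpha,u}=g_{\alpha+ut,u}\,h_t,\qquad t'=\frac{t}{\alpha(\alpha+ut)}.
\end{equation}
So $g_{\alpha,u}$ multiplies the width of a vector of slope $t$ by $\alpha+ut$, and preserves the order of slopes.

Distances on quotients of $G$ come from a right invariant metric, and finite sets are compared by Hausdorff distance. The letters $c,C$ denote positive constants that may change from line to line.

All systems are invertible, probability preserving, and defined on Polish spaces. A \emph{joining} of systems is an invariant measure on their product with the given marginals. We use two elementary facts. Distinct ergodic measures are mutually singular. A measure invariant under $\Id\times S$, where $S$ is ergodic for the second marginal, is a product.

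\section{The BCZ Maps of Non-Uniform Lattices, and Counting in Thin Windows}\label{sec:windows}

\subsection{The Cross Sections and Their Self-Similarity}

\begin{definition}
A \emph{cuspidal set} for a lattice $\Gamma<G$ is a non-empty finite union of orbits $\Gamma v$, where each $v\neq0$ is fixed by a non-trivial unipotent element of $\Gamma$. It is \emph{reduced} if no two of its vectors lie on the same ray from the origin.
\end{definition}

Examples of reduced sets are $\Lambda_q$ for $G_q$, and the visible holonomy vectors of a lattice surface for its Veech group. It is standard that a cuspidal set is closed and discrete, and that there is $c_0>0$ with $|v\wedge w|\geq c_0$ for any two non-parallel vectors in it.

Fix a reduced cuspidal set $\Lambda$ for $\Gamma$. Let $X=G/\Gamma$, with Haar probability measure $\mu$, and put $\Lambda_\xi=g\Lambda$ for $\xi=g\Gamma$. Let $\Omega$ be the set of $x\in X$ such that $\Lambda_x$ has a vector of slope $0$ and width $a(x)\le1$. Each orbit $\Gamma\sigma(1,0)^T\subset\Lambda$, $\sigma\in G$, contributes the points $g_{a,b}\sigma^{-1}\Gamma$, where $0<a\le1$ and $b$ is taken modulo a fixed multiple of $a$. Nearby points of $\Omega$ differ by a small element of $P$. Let $m$ be the probability measure on $\Omega$ proportional to $da\,db$.

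The \emph{BCZ map} $T$ of $(\Gamma,\Lambda)$ is the first return map of $h_t$ to $\Omega$. We write $T^nx=h_{R_n(x)}x$ for $n\in\ZZ$, and $R=R_1\geq c_0$. The numbers $R_n(x)$ are the slopes of the vectors of $\Lambda_x$ of width at most $1$. In the coordinates $h_tg_{a,b}$, Haar measure is a multiple of $dt\,da\,db$. As the horocycle flow is ergodic, it is the special flow over $(\Omega,m,T)$ with roof $R$, and $T$ is ergodic and aperiodic. For $(G_q,\Lambda_q)$ this system is $(\mathscr T^q,m_q,\BCZ_q)$ \cite[Theorems 2.2 and 3.1]{Taha}.

Dilating $\Lambda$ conjugates $T$ by some $s_r$. \emph{In \cref{sec:windows,sec:mixing,sec:joinings}, we dilate $\Lambda$ so that $\int R\,dm=1$.} Then
\begin{equation}\label{eq:transfer}
\int_\Omega\int_0^{c_0}F(h_tx)\,dt\,dm(x)\le\int_XF\,d\mu\qquad(F\geq0).
\end{equation}
Let $\cN(\xi;I,J)$ count the vectors of $\Lambda_\xi$ with width in $I$ and slope in $J$. We call $I\times J$ a \emph{window}. The above coordinates give
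\[
\bar\cN:=\int\cN(\xi;I,J)\,d\mu=|J|\int_I2a\,da,
\]
and so by \eqref{eq:transfer},
\begin{equation}\label{eq:first}
\int\cN(x;I,[0,t])\,dm\le C|I|\,t\qquad(I\subset(0,2],\ t\ge1).
\end{equation}

For $r\le1$, the set $\Omega^r=\{a\le r\}=s_r\Omega$ has measure $r^2$, and $s_r$ conjugates $T$ to the map induced on $\Omega^r$. Let $n+K_n(x,r)$ be the time of the $n$th return of $x\in\Omega^r$ to $\Omega^r$ under $T$. The conjugacy and Kac's lemma give
\begin{equation}\label{eq:similar}
T^ns_r^{-1}x=s_r^{-1}T^{n+K_n(x,r)}x,\qquad\int_{\Omega^r}K_n(x,r)\,dm=n(1-r^2).
\end{equation}

\subsection{An Ergodic Theorem with a Rate}

Call $f:\Omega\to[-1,1]$ \emph{Lipschitz} if $|f(px)-f(x)|\le C_f\|p-\Id\|$ whenever $p\in P$ and $x,px\in\Omega$. Such functions span a dense subspace of $L^1(m)$. The exponent $\eta\in(0,1)$ below will be decreased finitely many times.

\begin{lemma}\label{lem:rate}
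There is $\eta>0$ with these properties.
\begin{enumerate}
\item For $t\geq1$ and $\frac12\le r\le1$, we have $\|\cN(\cdot\,;(0,r],(0,t])-r^2t\|_{L^2(\mu)}\le Ct^{1-\eta}$.
\item For almost every $x$, we have $R_n(x)=n+o(|n|^{1-\eta})$ as $|n|\to\infty$.
\item If $f$ is Lipschitz, $k\in\ZZ$, and $f_k=f\cdot(f\circ T^k)$, then for $H\geq1$,
\[
\Big\|\frac1H\sum_{0\le n<H}f_k\circ T^n-\int f_k\,dm\Big\|_{L^1(m)}\le C(f)(1+|k|)H^{-\eta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the polynomial mixing of the horocycle flow \cite{RaMix}: for some $\eta_0\in(0,1)$ and some $L^2$-Sobolev norm, $|\int F\cdot(F\circ h_t)\,d\mu|\le C(1+|t|)^{-\eta_0}\|F\|_{\mathrm{Sob}}^2$ for all smooth real $F$ of mean zero.

We may assume $k\geq0$. Fix a smooth $\chi\geq0$ of integral $1$ supported in $[c_0/3,2c_0/3]$. For a function $\phi$ on $\Omega$, put $\tilde\phi(h_tx)=\chi(t)\phi(x)$, where $0\le t<R(x)$. We claim that for small $\delta$,
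\begin{equation}\label{eq:modulus}
\|\tilde f_k\circ g-\tilde f_k\|_{L^1(\mu)}\le C(1+k)\delta^{1/3}\qquad\text{if }\|g-\Id\|\le\delta.
\end{equation}
By the symmetry between $g$ and $g^{-1}$, it suffices to integrate over the points $\xi=h_tx$ with $t$ in the support of $\chi$. For these, $g\xi=h_{t'}px$ with $|t'-t|,\|p-\Id\|=O(\delta)$. Put $L=\delta^{-1/3}$. Discard the $x$ with $R_k(x)>L$, and the $x$ for which $\Lambda_x$ has a vector of slope in $[0,L]$ and width within $C\delta L$ of $1$. By \eqref{eq:first}, they have measure $O(k/L+\delta L^2)$. For the other $x$, \eqref{eq:shear} gives $px\in\Omega$ and $T^kpx=p'T^kx$, with $\|p'-\Id\|=O(\delta L)$. This proves \eqref{eq:modulus}.

Smoothing $\tilde f_k$ at scale $\delta$ produces a function of Sobolev norm $O(\delta^{-C})$. Hence
\[
\Big\|\frac1t\int_0^t\tilde f_k\circ h_\tau\,d\tau-\int f_k\,dm\Big\|_{L^2(\mu)}\le C(1+k)^{1/2}\delta^{1/6}+C\delta^{-C}t^{-\eta_0/2}.
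\]
Take for $\delta$ a small power of $1/t$. The integral over $[0,t]$ differs by $O(1)$ from the sum of $f_k$ over the visits to $\Omega$ during $(0,t]$. With $f=1$ we get the first claim for $r=1$, and conjugation by $s_r$ gives the other values of $r$.

The sum over the first $H$ visits differs from the sum over the visits during $(0,H]$ by at most $|\cN(\cdot\,;(0,1],(0,H])-H|$. With \eqref{eq:transfer}, this gives the third claim. Finally, Chebyshev's inequality and the Borel-Cantelli lemma along $t=n^{2/\eta}$, followed by monotonicity in $t$, give $\cN(\xi;(0,1],(0,t])=t+O_\xi(t^{1-\eta/2})$ almost everywhere. The same holds for negative times, and the second claim follows after decreasing $\eta$.
\end{proof}

\subsection{The Number of Vectors in a Thin Window}

The unfolding in the next proof is the usual one for pairs in a discrete orbit; see \cite{BF}.

\begin{lemma}\label{lem:windows}
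Let $I\subset(0,\infty)$ be a bounded Borel set, $J$ a bounded interval, and $\cN=\cN(\cdot\,;I,J)$.
\begin{enumerate}
\item We have $\int\cN(\cN-1)\,d\mu\le C\bar\cN^2$.
\item If $I\subset[\frac12,2]$ and $|J|\geq1$, then $\int(\cN-\bar\cN)^2\,dm\le C(1+\bar\cN+\bar\cN^2|J|^{-\eta})$.
\item Fix $B\geq1$. Uniformly over intervals $I\subset[\frac12,1]$ of length $B/n$,
\[
m\{x\mid a(T^jx)\notin I\text{ for all }1\le j\le n\}\le C/B+o(1)\qquad(n\to\infty).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma$ acts freely on the pairs $(v,w)\in\Lambda^2$ with $v\wedge w>0$. Unfolding turns each orbit of pairs into an integral over $G$, in which we may take $v=(1,0)^T$ and $w=(w_1,w_2)^T$, with $w_2=v\wedge w$. If $g=h_{-\tau}g_{a,b}$, then $gv$ has width $a$ and slope $\tau$, while $gw$ has width $a'=aw_1+bw_2$ and slope $\tau+w_2/(aa')$. Since $db=da'/w_2$, we get, with $t=|J|$,
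\begin{equation}\label{eq:pairs}
\int\cN(\cN-1)\,d\mu=\int_I\int_I\frac{\Psi(aa't)}{aa'}\,da\,da',\qquad\Psi(y)=c_\Gamma\sum_{\Gamma(v,w)}\frac{\max(y-v\wedge w,0)}{v\wedge w},
\end{equation}
for a constant $c_\Gamma>0$. The function $\Psi$ is non-decreasing, and vanishes on $[0,c_0]$.

Take $I=(1-\delta,1]$ with $\delta=t^{-\eta/2}$ and $t$ large. By \cref{lem:rate}, the left side of \eqref{eq:pairs} is $4\delta^2t^2(1+O(\delta))$. The right side lies between $\delta^2\Psi((1-\delta)^2t)$ and $\delta^2(1-\delta)^{-2}\Psi(t)$. Thus $\Psi(y)=4y^2(1+O(y^{-\eta/2}))$.

Inserting this in \eqref{eq:pairs} gives the first claim, and also the second with $\mu$ in place of $m$. For $I\subset(0,2]$, replacing $x$ by $h_\tau x$, $0\le\tau\le c_0$, changes $\cN$ by $O(1)$. So \eqref{eq:transfer} gives the second claim. For the third, $R_n\geq n/2$ outside a set of measure $o(1)$, and we apply Chebyshev's inequality with $J=(0,n/2]$.
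\end{proof}

\section{Mixing of the BCZ Maps}\label{sec:mixing}

\begin{theorem}\label{thm:mixing}
The BCZ map of every reduced cuspidal set is mixing.
\end{theorem}

We start with a form of the argument of Cheung and Quas \cite{CQ}, which we will use again in \cref{sec:joinings}.

\begin{lemma}\label{lem:coboundary}
Let $V$ be a cuspidal set for $\Gamma$, not necessarily reduced, and let $\zeta:V\to S^1$ be $\Gamma$-invariant. Suppose that $F:X\to S^1$ is measurable, and that for each $t>0$ and almost every $\xi=g\Gamma$,
\[
F(h_t\xi)=F(\xi)\prod_v\zeta(v),
\]
where $v$ runs over the vectors of $V$ for which $gv$ is in the window $(0,1]\times(0,t]$. Then $\zeta\equiv1$.
\end{lemma}

\begin{proof}
The function $F_r=F\circ s_r^{-1}$ satisfies the same equation for the window $(0,r]\times(0,t]$, and $F/F_r\to1$ in measure as $r\uparrow1$. So the product of $\zeta$ over the window $(r,1]\times(0,t]$ tends to $1$ in measure, uniformly in $t$.

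Take $t=\epsilon/(1-r)$, and let $\cN$ count the vectors of $gV$ in this window. The shortest vectors of $V$ on each ray form a reduced set $V^*$, and $V\subset\bigcup_\beta\beta V^*$ for finitely many $\beta$. For $r$ near $1$, the window holds at most one vector of $gV$ on each ray. Hence $\cN$ is at most the number of vectors of $gV^*$ in $\bigcup_\beta(r/\beta,1/\beta]\times(0,t]$, and \cref{lem:windows} gives $\int\cN(\cN-1)\,d\mu\le C\epsilon^2$.

A given orbit $\Gamma v\subset V$ contributes at least $c\epsilon$ to $\int\cN\,d\mu$. So with probability at least $c\epsilon-C\epsilon^2$ the window holds exactly one vector, which comes from that orbit. Fixing a small $\epsilon$ and letting $r\uparrow1$ gives $\zeta(v)=1$.
\end{proof}

\begin{proof}[Proof of \cref{thm:mixing}]
An eigenfunction of $T$, extended to $X$ so as to be constant between visits to $\Omega$, satisfies the hypothesis of \cref{lem:coboundary} with $\zeta$ equal to its eigenvalue. So $T$ is weakly mixing.

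Let $f,f':\Omega\to[-1,1]$ be measurable with $\int f\,dm=0$, and set
\[
F(x,y)=\Big(\frac1H\sum_{0\le j<H}f'(T^jx)f(T^jy)\Big)^2,\qquad I_n=\int F(x,T^nx)\,dm.
\]
Then $(\int f'\cdot(f\circ T^n)\,dm)^2\le I_n$. Fix positive integers $B,L$, and cut $(1-BL/n,1]$ into $L$ intervals of length $B/n$. The function $F$ is a finite sum of products of bounded functions of one variable, and each of these changes by $o(1)$ in $L^1$ under $s_r^{-1}$ as $r\to1$. As the induced map preserves $m$ on $\Omega^r$, \eqref{eq:similar} gives
\[
I_n=\int_{\Omega^{1-BL/n}}F(x,T^{n+K_n(x,r)}x)\,dm+o(1)\qquad(n\to\infty),
\]
uniformly for $r\in(1-BL/n,1]$. We average this over $r$, and discard two kinds of pairs $(x,r)$.

First, those with $K_n(x,r)\geq B^2L$. By \eqref{eq:similar}, they have measure at most $2/B$. Second, those for which the level set of the monotone function $K_n(x,\cdot)$ through $r$ is longer than $3B/n$. Such a level set covers one of the two intervals adjacent to that of $r$. This interval contains no $a(T^jx)$ with $1\le j\le n$, since such a value makes $K_n(x,\cdot)$ jump. By \cref{lem:windows}, these pairs have measure at most $C/B+o(1)$.

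Among the remaining pairs, each value of $K_n(x,\cdot)$ has weight at most $3/L$. Hence
\[
I_n\le\frac3L\sum_{0\le k<B^2L}\int F(x,T^{n+k}x)\,dm+\frac CB+o(1).
\]
By the mean ergodic theorem, the first term tends to $3B^2\iint F\,dm\,dm$ as $L\to\infty$, uniformly in $n$. So $\limsup I_n\le3B^2\iint F\,dm\,dm+C/B$. By weak mixing, the double integral tends to $0$ as $H\to\infty$. Letting $H\to\infty$ and then $B\to\infty$ finishes the proof.
\end{proof}

\section{The Joinings of the BCZ Maps}\label{sec:joinings}

Let $T,T'$ be the BCZ maps of $(\Gamma,\Lambda)$ and $(\Gamma',\Lambda')$, both with mean return time $1$. If $M\in G$ is such that $\hat\Gamma=\Gamma\cap M\Gamma'M^{-1}$ is a lattice, then $\hat X=G/\hat\Gamma$ covers $X$ and $X'$ through
\begin{equation}\label{eq:covers}
\pi(g\hat\Gamma)=g\Gamma,\qquad\pi'(g\hat\Gamma)=gM\Gamma'.
\end{equation}
If moreover $M\Lambda'=\Lambda$, these maps carry the BCZ system $(\hat\Omega,\hat m,\hat T)$ of $(\hat\Gamma,\Lambda)$ onto those of $T$ and $T'$. In that case $\rho_{M,j}=(\pi,T'^j\circ\pi')_*\hat m$ is an ergodic joining for each $j\in\ZZ$.

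\begin{theorem}\label{thm:main}
BCZ maps of reduced cuspidal sets have the following properties.
\begin{enumerate}
\item If $\rho$ is an ergodic joining of $T$ with any system $(Z,\nu,S)$, and $\rho\neq m\times\nu$, then there is $d<\infty$ such that almost every conditional measure $\rho_z$ is uniform on $d$ points, no two of them on the same $T$-orbit.
\item The ergodic joinings of $T$ and $T'$ are $m\times m'$ and the $\rho_{M,j}$ with $M\Lambda'=\Lambda$.
\item A joining of finitely many BCZ maps with pairwise independent coordinates is the product measure.
\end{enumerate}
\end{theorem}

For the Hecke triangle groups, this takes the following form.

\begin{theorem}\label{thm:hecke}
Let $\rho$ be an ergodic joining of $\BCZ_{q_1},\dots,\BCZ_{q_k}$. There are integers $n_1,\dots,n_k$ and a partition of $\{1,\dots,k\}$ such that the coordinates of different classes are jointly independent, and such that $q_i=q_j$ and $x_i=\BCZ_{q_i}^{n_i-n_j}(x_j)$ almost surely whenever $i,j$ are in the same class.
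\end{theorem}

\begin{proof}
The stabilizer of $\Lambda_q$ in $G$ is $G_q$ \cite[Lemma 2.1]{Taha}. If $M\Lambda_{q'}$ is a dilate of $\Lambda_q$, then $MG_{q'}M^{-1}=G_q$, and $q=q'$ because $G_q$ has covolume $\pi(1-2/q)$. For $q=q'$, the condition $M\Lambda_q=\Lambda_q$ says that $M\in G_q$, so $\rho_{M,j}$ lives on the graph of $\BCZ_q^j$. By the second claim of \cref{thm:main}, any two coordinates are therefore independent or related by a power. The latter is an equivalence relation, and we apply the third claim to one coordinate from each class.
\end{proof}

The three claims of \cref{thm:main} are proved in the next three subsections.

\subsection{Non-Product Joinings Have Finite Fibers}

For $p=g_{\alpha,u}$, put $|p|=|\alpha-1|+|u|^{1/2}$. The orbits of $x$ and $px$ typically fall out of step after about $1/|p|$ iterations.

Let $\rho$ be a joining of $T$ with $(Z,\nu,S)$. Fix a Lipschitz $f$ with $\int f\,dm=0$, a measurable $\phi:Z\to[-1,1]$, and $\beta\in(0,1)$. For positive integers $N,\kappa$, let $E(N,\kappa)$ be the set of $(x,z)$ that have a \emph{companion}: a point $px\in\Omega$, with $p\in P$ and $1/N\le|p|\le2/N$, such that
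\[
\frac1n\sum_{0\le j<n}f(T^jpx)\,\phi(S^jz)\geq\beta\qquad\text{for all }N\le n\le\kappa^{100}N.
\]
This set is analytic, and hence $\rho$-measurable.

\begin{proposition}\label{prop:companions}
There is $\kappa_0$ such that $\rho(E(N,\kappa))\le\kappa^{-2}$ whenever $\kappa_0\le\kappa\le\log_2N$.
\end{proposition}

The idea is that otherwise one orbit segment acquires many companions. Each is a copy of that segment with a slowly varying shift of the index. By mixing, the copies are nearly orthogonal, so they cannot all correlate with $\phi$.

\begin{proof}
Put $L=\kappa^{100}$, $n_*=LN$, and $H=\lfloor\sqrt N\rfloor$. Below, $o(1)$ refers to $\kappa\to\infty$, uniformly in $N\geq2^\kappa$. Every fixed power of $L$ is $N^{o(1)}$.

\emph{Step 1: Regular orbits.} Outside a set of measure $o(\kappa^{-2})$, the point $x$ has three properties.
\begin{enumerate}
\item[(a)] $R_{2n_*}(x)\le3n_*$.
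\item[(b)] For each power of two $w\in[1/(2N),30L/N]$, cut the window $(1-2w,1+2w]\times(0,3n_*]$ into a $\kappa^{10}\times\kappa^{10}$ grid of equal windows. Each of them satisfies $|\cN-\bar\cN|\le\kappa^{-10}\bar\cN$.
\item[(c)] Cut $[0,n_*)$ into blocks of $H$ consecutive integers and a remainder. On all but a proportion $1/\kappa$ of the blocks, the average of $f_k(T^nx)$ is within $1/\kappa$ of $\int f_k\,dm$ for all $|k|\le L^3$.
\end{enumerate}
Indeed, (a) and (c) fail with probability $O(N^{-c})$ by \cref{lem:rate}. In (b) there are $O(\kappa^{20}\log\kappa)$ windows, each with $\bar\cN\geq c\kappa^{80}$. By \cref{lem:windows}, each fails with probability $O(\kappa^{-60}+N^{-c})$.

\emph{Step 2: Many companions.} Suppose that $E=E(N,\kappa)$ has measure greater than $\kappa^{-2}$. Put $n_0=\lfloor\beta n_*/8\rfloor$, and fix an integer $W>2/\beta^2$. By invariance of $\rho$, there is $(x,z)$ such that $x$ satisfies (a)--(c) and $(T^nx,S^nz)\in E$ for at least $\frac12\kappa^{-2}n_0$ values $n\in[1,n_0]$. For large $\kappa$, we can choose $2W$ of these values $n_i$ that are at least $\kappa^{-3}n_*$ apart. Let $y_i=g_{\alpha_i,u_i}T^{n_i}x$ be corresponding companions, and put $F_i(n)=f(T^{n-n_i}y_i)$. Then
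\begin{equation}\label{eq:correlate}
\sum_{n_0\le n<n_*}F_i(n)\,\phi(S^nz)\geq\beta n_*-2n_0\geq\tfrac34\beta n_*.
\end{equation}

\emph{Step 3: The shifts.} Put $t_i=R_{n_i}(x)$ and $\omega_i(t)=\alpha_i+u_i(t-t_i)$. Let $w_i$ be the least power of two that is at least $|\alpha_i-1|+3n_*|u_i|$. It lies in the range of (b), and $|\omega_i-1|\le w_i$ on $[0,3n_*]$. Put $B_i=w_in_*\in[L/2,30L^2]$.

By \eqref{eq:shear}, the visits of $y_i$ to $\Omega$ correspond, in order, to the vectors of $\Lambda_x$ whose width $a$ and slope $t$ satisfy $a\,\omega_i(t)\le1$. Among the vectors with slope in $(t_i,t]$, let $K_i(t)$ be the number with $a\le1$ minus the number with $a\,\omega_i\le1$. If the vector of slope $t=R_n(x)\in(t_i,3n_*]$ satisfies both inequalities, then
\begin{equation}\label{eq:shift}
T^{\,n-n_i-K_i(t)}y_i=p\,T^nx,\qquad\|p-\Id\|=O(L/N).
\end{equation}
The number $K_i(t)$ is a signed count in the region between the curves $a=1$ and $a=1/\omega_i$. The boundary of this region meets $O(\kappa^{10})$ windows of the grid for $w_i$. So (b) gives
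\begin{equation}\label{eq:poly}
K_i(t)=\int_{t_i}^t(1-\omega_i^{-2})\,d\tau+O(\kappa^{-10}B_i)=Q_i(t)+O(\kappa^{-10}B_i),
\end{equation}
where $Q_i(t)=2(\alpha_i-1)(t-t_i)+u_i(t-t_i)^2$. The maximum of $|Q_i|$ on $[0,3n_*]$ is comparable to $B_i$.

\emph{Step 4: The shifts are far apart.} The $t_j$ are at least $c_0\kappa^{-3}n_*$ apart. By Lagrange interpolation, for each $i$ we have $|Q_i(t_j)|\geq c\kappa^{-6}B_i$ for all but at most two indices $j$, one of which is $i$. Going through the indices in decreasing order of $B_i$, we can keep $W$ of them so that $B_i\geq B_j$ and $|Q_i(t_j)|\geq c\kappa^{-6}B_i$ whenever $i<j$.

As $Q_j(t_j)=0$, the maximum of $|Q_i-Q_j|$ on $[0,3n_*]$ is at least $c\kappa^{-6}B_i$. This polynomial has degree at most two, so $|Q_i-Q_j|\geq\kappa^{-8}B_i$ outside at most two intervals of length $O(n_*/\kappa)$. Since $R\geq c_0$, \eqref{eq:poly} shows that
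\begin{equation}\label{eq:apart}
|K_i(R_n(x))-K_j(R_n(x))|\geq\kappa
\end{equation}
for all but $O(n_*/\kappa)$ of the $n\in[n_0,n_*)$.

\emph{Step 5: Orthogonality.} By (b), only $O(L^2)$ vectors have slope in $(0,3n_*]$ and width within $2w_i$ of $1$ for some $i$. Hence $|K_i|=O(L^2)=o(H)$. Moreover, for all but $O(L^2)$ blocks in $[n_0,n_*)$, no such vector occurs during the block or its two neighbors. There each $K_i$ is a constant $k_i$, and \eqref{eq:shift} gives $F_i(n)=f(T^{n+k_i}x)+o(1)$ on the block. So the average of $F_iF_j$ over the block is that of $f_{k_j-k_i}(T^nx)$, up to $o(1)$.

By (c), \eqref{eq:apart}, and \cref{thm:mixing}, this average is $o(1)$ for all but a proportion $o(1)$ of the blocks. Thus $\sum_{n_0\le n<n_*}F_i(n)F_j(n)=o(n_*)$ for $i\neq j$. Summing \eqref{eq:correlate} over $i$ and applying the Cauchy-Schwarz inequality gives $\frac9{16}\beta^2W^2\le W+o(1)$. For large $\kappa$ this contradicts the choice of $W$.
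\end{proof}

\begin{proof}[Proof of the first claim of \cref{thm:main}]
As $\rho$ is not the product, we can choose $f,\phi$ as above with $\int f\otimes\phi\,d\rho=2\beta>0$. By the ergodic theorem, there is a set $\mathcal G$ of positive measure on which all the Birkhoff averages of $f\otimes\phi$ beyond a fixed length are at least $\beta$.

Suppose that the measures $\rho_z$ have no atoms. A subset of $\Omega$ has only countably many isolated points. So for almost every $(x,z)\in\mathcal G$, there are $p\neq\Id$ arbitrarily close to $\Id$ with $(px,z)\in\mathcal G$. Then $(x,z)\in E(2^k,k)$ for infinitely many $k$. This contradicts \cref{prop:companions} and the Borel-Cantelli lemma.

The invariant function $\rho_z(\{x\})$ is therefore a positive constant $1/d$. Suppose that, for some $j\neq0$, both $x$ and $T^jx$ are atoms of $\rho_z$ with positive probability. Then the ergodic measures $\rho$ and $(T^j\times\Id)_*\rho$ are not singular, and so are equal. The finite set of atoms is then $T^j$-invariant, which contradicts aperiodicity.
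\end{proof}

\subsection{The Joinings of Two BCZ Maps}

We follow the renormalization strategy of \cite{Ra86}, and begin with a version of the Basic Lemma of that paper. Take $\eta$ to be valid for both maps, and put $\gamma=\eta/4$.

Let $\inj(\xi)=\inf\{\|g-\Id\|\mid g\xi=\xi,\ g\neq\Id\}$. Let $Y(C_0)$ be the set of $\xi\in X'$ with $\inj(D_\ell\xi)\geq C_0^{-1}\ell^{-\gamma}$ for all powers of two $\ell\geq1$. Since $\mu'\{\inj<\epsilon\}=O(\epsilon)$, the union of the $Y(C_0)$ has full measure. It is invariant under the horocycle flow, so it also contains $m'$-almost every point.

For $p=g_{\alpha,u}$, define $\ell(p)$ as the solution of $|\log\alpha|+\ell|u|=\ell^{-\eta}$, with $\ell(\Id)=\infty$. Then $\ell(p)\to\infty$ as $p\to\Id$, and $D_\ell pD_\ell^{-1}=\Id+O(\ell^{-\eta})$ for $1\le\ell\le\ell(p)$. A function $\tau$ on a set $A\subset\RR$ is a \emph{$C_0$-clock} if
\[
|\tau(t')-\tau(t)-(t'-t)|\le C_0(1+|t'-t|)^{1-\eta}\qquad(t,t'\in A).
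\]

\begin{lemma}\label{lem:basic}
Let $L\geq1$, $\xi_1,\xi_2\in X'$, and let $\tau_1,\tau_2$ be $C_0$-clocks on $A\subset[0,L]$. Suppose that for $t\in A$,
\[
h_{\tau_1(t)}\xi_1\in Y(C_0),\qquad h_{\tau_2(t)}\xi_2=p_t\,h_{\tau_1(t)}\xi_1,\qquad p_t\in P.
\]
\begin{enumerate}
\item For each power of two $\ell\geq1$, the set $\{t\in A\mid\ell\le\ell(p_t)<2\ell\}$ has measure at most $C_1(\ell+L\ell^{-\gamma})$, where $C_1=C_1(C_0)$.
\item Given $\beta>0$, there are $\epsilon,C_2>0$, depending only on $C_0$ and $\beta$, with the following property. If $|A|\geq\beta L$, and if $\|p_t-\Id\|\le\epsilon$ and $|\tau_i(t)-t|\le C_0L^{1-\eta}$ on $A$, then $\dist(D_L\xi_1,D_L\xi_2)\le C_2L^{-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, we may assume that $\ell$ is large. Let $t,t'$ belong to the set in question, with $|t'-t|\le\ell^{1+\gamma}$. Write $p_t=g_{\alpha,u}$, $p_{t'}=g_{\alpha',u'}$, and $\Delta_i=\tau_i(t')-\tau_i(t)$. The element
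\[
g=(h_{-\Delta_1}p_{t'}^{-1}h_{\Delta_1})\,h_{\Delta_2-\Delta_1}\,p_t
\]
fixes $h_{\tau_1(t)}\xi_1$. We have $\Delta_1/\ell=O(\ell^\gamma)$ and $(\Delta_2-\Delta_1)/\ell=O(\ell^{\gamma-\eta})$. Hence $D_\ell gD_\ell^{-1}=\Id+O(\ell^{2\gamma-\eta})=\Id+O(\ell^{-2\gamma})$. By the definition of $Y(C_0)$, this forces $g=\Id$, that is, $h_{\Delta_2}p_t=p_{t'}h_{\Delta_1}$. Comparing entries gives
\[
\alpha'=\alpha+u\Delta_1,\qquad\Delta_2=\Delta_1/(\alpha\alpha').
\]
Suppose that $\alpha,\alpha'$ lie on the same side of $1$, and that $|t'-t|\geq\ell$. The clock inequalities then give $|\log\alpha|+|\log\alpha'|=O(|t'-t|^{-\eta})$, and so $u=O(|t'-t|^{-1-\eta})$. As $\ell(p_t)<2\ell$, it follows that $|t'-t|=O(\ell)$. So in each interval of length $\ell^{1+\gamma}$, our set is covered by two intervals of length $O(\ell)$. This proves the first claim.

For the second, take $\epsilon$ so small that $\ell(p_t)\geq\ell_1$ on $A$, where $\ell_1$ is a large power of two. Sum the first claim over $\ell_1\le\ell\le cL$. For suitable $\ell_1$ and $c$ the total is less than $\beta L$, so some $t\in A$ has $\ell(p_t)\geq cL$. Then
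\[
D_L\xi_2=h_{-\tau_2(t)/L}\,(D_Lp_tD_L^{-1})\,h_{\tau_1(t)/L}\,D_L\xi_1,
\]
and the matrix in front of $D_L\xi_1$ is $\Id+O(L^{-\eta})$.
\end{proof}

The lemma also applies when $p_t$ is replaced by an element of $G$ near $\Id$. We write that element as $h_\delta p_t$, and absorb $\delta$ into $\tau_2$.

\begin{proof}[Proof of the second claim of \cref{thm:main}]
Let $\rho\neq m\times m'$ be an ergodic joining. By the first claim applied to $T'$, the conditional measure over $x$ is uniform on a set $\psi(x)\subset\Omega'$ of $d$ points, and $\psi(Tx)=T'\psi(x)$. Extend $\psi$ to $X$ by $\psi(h_tx)=\psi(x)$ for $0\le t<R(x)$.

For $y\in\psi(\xi)$, let $\sigma(t)=R'_n(y)$, where $n$ is the signed number of visits of $\xi$ to $\Omega$ between times $0$ and $t$. Then $(\xi,y)\mapsto(h_t\xi,h_{\sigma(t)}y)$ is the special flow over $\rho$ with roof $R$. It preserves the measure for which $\xi$ has law $\mu$ and $y$ is uniform in $\psi(\xi)$. By \cref{lem:rate}, almost surely $\sigma(t)=t+o(|t|^{1-\eta})$.

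Choose $C_0$ with $\mu'(Y(C_0))>0.99$, and a compact $\cK\subset X$ with $\mu(\cK)>0.99$, such that $\psi$ is continuous on $\cK$ and
\[
\psi(\xi)\subset Y(C_0),\qquad|\sigma(t)-t|\le C_0(1+|t|)^{1-\eta}\qquad(\xi\in\cK,\ y\in\psi(\xi),\ t\in\RR).
\]
For almost every $(\xi,y)$, the function $\sigma$ is then a $C_0$-clock on $\{t\mid h_t\xi\in\cK\}$. Put $\psi_L(\xi)=D_L\psi(D_L^{-1}\xi)$.

\emph{Step 1: For each $g\in G$, $\dist(\psi_L(g\xi),g\psi_L(\xi))\to0$ in measure as $L\to\infty$.} The elements $g$ with this property form a group. It contains each $h_t$, because $\sigma(Lt)/L\to t$. So it suffices to treat $g=g_{1,u}$ for small $u>0$.

Put $\xi'=g_{1,u/L}\xi$ and $\theta(t)=t/(1+ut/L)$. By \eqref{eq:shear}, the points $h_{\theta(t)}\xi'$ and $h_t\xi$ are $O(u)$ apart for $0\le t\le L$. With probability tending to $1$, both lie in $\cK$ for at least half of these $t$, and all the functions $\sigma$ attached to $\xi$ and $\xi'$ satisfy $|\sigma(t)-t|\le L^{1-\eta}$ on $[0,L]$.

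Fix $y\in\psi(\xi)$. By the uniform continuity of $\psi$ on $\cK$ and the pigeonhole principle, there are $y'\in\psi(\xi')$, with function $\sigma'$, and a set $A$ of such times with $|A|\geq L/(2d)$, on which $h_{\sigma'(\theta(t))}y'$ is close to $h_{\sigma(t)}y$. By \eqref{eq:shear} again, it is close to $h_{\theta(\sigma(t))}g_{1,u/L}y$. These distances are uniformly small when $u$ is small.

We apply \cref{lem:basic} on $\theta(A)$ with $\xi_1=y'$, $\xi_2=g_{1,u/L}y$, $\tau_1=\sigma'$, and $\tau_2=\theta\circ\sigma\circ\theta^{-1}$. To see that $\tau_2$ is a clock, write
\[
\theta(\sigma(t))-\theta(t)=(\sigma(t)-t)\cdot\frac1{(1+ut/L)(1+u\sigma(t)/L)}.
\]
Between $t,t'\in A$, the first factor changes by $O((1+|t'-t|)^{1-\eta})$, and it is at most $L^{1-\eta}$ in size. The second is bounded, and changes by $O((1+|t'-t|)/L)$. So $\tau_2$ is a clock with a constant independent of $u$ and $L$.

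For small $u$, the lemma gives $\dist(D_Ly',g_{1,u}D_Ly)=O(L^{-\eta})$. The same argument finds $y$ when $y'$ is given. Since $D_L\xi'=g_{1,u}D_L\xi$, and $D_L$ preserves $\mu$, Step 1 follows.

\emph{Step 2: An algebraic limit.} The laws of the points $D_Ly$, $L\geq1$, are tight. Indeed, $D_Ly$ is within $O(1/L)$ of $D_Lh_\tau y$ for $\tau$ uniform in $[0,1]$, the law of $h_\tau y$ is absolutely continuous with respect to $\mu'$, and $D_L$ preserves $\mu'$.

By Step 1 and Fubini's theorem, we can therefore choose a bounded family $g_L\in G$ such that the sets $\psi_L(g_L\Gamma)$ stay in a compact set, and $\dist(\psi_L(gg_L\Gamma),g\psi_L(g_L\Gamma))\to0$ locally in measure in $g$. Along a subsequence, $g_L^{-1}\psi_L(g_L\Gamma)$ converges to a non-empty finite set $\mathcal M\subset X'$. Then $\psi_L(g\Gamma)\to g\mathcal M$ locally in measure on $G$.

The left side depends only on $g\Gamma$, so $\mathcal M$ is $\Gamma$-invariant. Pick $M\Gamma'\in\mathcal M$. Its stabilizer $\hat\Gamma=\Gamma\cap M\Gamma'M^{-1}$ has finite index in $\Gamma$, and so is a lattice. With $\pi,\pi'$ as in \eqref{eq:covers}, the distance from $D_L\pi'\hat\xi$ to the nearest point of $D_L\psi(\pi\hat\xi)$ tends to $0$ in measure on $\hat X$ along the subsequence.

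\emph{Step 3: The limit lies on the same orbits.} Consider the pairs $(\hat\xi,y)$ with $y\in\psi(\pi\hat\xi)$, with the measure preserving flow $(h_t\hat\xi,h_{\sigma(t)}y)$. Given a small $\epsilon>0$, let $\mathcal A$ be the set of pairs such that
\[
\pi\hat\xi\in\cK,\qquad D_L\pi'\hat\xi\in Y(C_0),\qquad D_Ly=h_\delta\,p\,D_L\pi'\hat\xi,
\]
with $p\in P$ and $|\delta|,\|p-\Id\|\le\epsilon$. Such $\delta,p$ are unique. By Step 2, we can fix $L$ so that $\mathcal A$ has measure at least $1/(2d)$.

For a given pair, let $A$ be the set of $t\in[0,L']$ for which its image at time $Lt$ lies in $\mathcal A$. Apply the first claim of \cref{lem:basic} with $\xi_1=D_L\pi'\hat\xi$, $\xi_2=D_Ly$, $\tau_1(t)=t$, and $\tau_2(t)=\sigma(Lt)/L+O(\epsilon)$. The clock constant does not depend on $L$ or $\epsilon$. Integrate over pairs, divide by $L'$, and let $L'\to\infty$. We find that the part of $\mathcal A$ where $\ell\le\ell(p)<2\ell$ has measure at most $C_1\ell^{-\gamma}$.

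If $\epsilon$ is small, only large powers of two $\ell$ occur, and these bounds add up to less than $1/(2d)$. So $p=\Id$ on a set of positive measure. By the ergodicity of the horocycle flow on $\hat X$, for almost every $\hat\xi$ some $y\in\psi(\pi\hat\xi)$ lies on the horocycle orbit of $\pi'\hat\xi$. By the first claim of the theorem, this $y$ is unique.

\emph{Step 4: The cuspidal sets agree.} Let $y_0$ be the last visit of $\pi'\hat\xi$ to $\Omega'$ at a time $\le0$, and define $j(\hat\xi)\in\ZZ$ by $y=T'^{j(\hat\xi)}y_0$. Under the flow, $y$ advances when $\pi\hat\xi$ visits $\Omega$, and $y_0$ advances when $\pi'\hat\xi$ visits $\Omega'$. So for $\hat\xi=g\hat\Gamma$, the difference $j(h_t\hat\xi)-j(\hat\xi)$ is the number of vectors of $g\Lambda$ in $(0,1]\times(0,t]$ minus the number of vectors of $gM\Lambda'$ there.

Apply \cref{lem:coboundary} on $\hat X$ with $V=\Lambda\cup M\Lambda'$ and $F=e^{\mathrm ij}$. Here $\zeta=e^{\mathrm i}$ on $\Lambda\setminus M\Lambda'$, $\zeta=e^{-\mathrm i}$ on $M\Lambda'\setminus\Lambda$, and $\zeta=1$ on the intersection. We conclude that $\Lambda=M\Lambda'$. Then $j$ is invariant, and so constant. The joining $\rho_{M,j}$ is carried by the graph of $\psi$, so $\rho_{M,j}\le d\rho$. By ergodicity, $\rho=\rho_{M,j}$.
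\end{proof}

\subsection{The Joinings of Several BCZ Maps}

For flows, finite fibers imply that pairwise independent joinings are products, by work of V. Ryzhikov and J.-P. Thouvenot \cite{RT}. We have no flow, and use the dilations $s_r$ instead.

\begin{proposition}\label{prop:triple}
An ergodic joining $\rho$ of $(Z,\nu,S)$, $T$, and $T'$ with pairwise independent coordinates is the product measure.
\end{proposition}

\begin{proof}
Suppose not. There are a measurable $\phi:Z\to[-1,1]$ and Lipschitz $f,f'$ with $\int f'\,dm'=0$ and $\int\phi\otimes f\otimes f'\,d\rho=3\beta>0$. By the first claim of \cref{thm:main}, the conditional measure over $(z,x)$ is uniform on a set $\psi(z,x)\subset\Omega'$ of $d$ points.

Let $w=(z,x,y)$ have law $\rho$, and put $r=1-1/N$. When $x\in\Omega^r$, which has probability $1-o(1)$ as $N\to\infty$, let $x'=s_r^{-1}x$. Let $y'$ be a point of $\psi(z,x')$ nearest to $y$, and put $w'=(z,x',y')$. Since $z$ and $x$ are independent, the law of $w'$ is at most $d\rho$. By Lusin's theorem, $y'=py$ with $p\in P$ tending to $\Id$ in probability.

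\emph{Step 1: $N|p|$ is bounded in probability.} Fix $\epsilon>0$. With probability $1-O(\epsilon)$, the Birkhoff averages of $\phi\otimes f\otimes f'$ at $w'$ beyond a fixed length are at least $2\beta$. By \eqref{eq:similar}, with probability $1-O(\epsilon)$ we also have $K_n(x,r)=0$ for $n\le\epsilon N$, and so $f(T^nx')=f(T^nx)+O(1/N)$ for these $n$.

Define $E(\cdot,\cdot)$ for the joining of $T'$ with $S\times T$, and the functions $f'$ and $\phi\otimes f$. On the above events, if $2^{-k}\le|p|\le2^{1-k}$ with $k$ large and $2^k\le\epsilon N$, then
\[
(y,(z,x))\in E(2^k,\kappa_k),\qquad\kappa_k=\min\big(k,\lfloor(\epsilon N2^{-k})^{1/100}\rfloor\big).
\]
For large constants $k_0,C_3$, the sum of $\kappa_k^{-2}$ over the $k\geq k_0$ with $2^k\le\epsilon N/C_3$ is less than $\epsilon$. As $|p|\le2^{-k_0}$ with probability $1-o(1)$, Step 1 follows from \cref{prop:companions}.

\emph{Step 2: A bounded shift.} Let $n=BN$, with $B$ a large fixed integer. By \eqref{eq:similar} and \cref{lem:windows}, the number $j=K_n(x,r)$ lies in $[1,B^2]$ with probability at least $1-C/B-o(1)$. Also $T^nx'=s_r^{-1}T^{n+j}x$.

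When $|p|=O(1/N)$, the matrix $p$ multiplies the widths of the vectors with slope in $[0,3n]$ by $1+O(1/N)$. By \eqref{eq:first}, the expected number of vectors of $\Lambda'_y$ with such slopes and with width $1+O(1/N)$ is bounded. Moreover, $R'_n(y')\le2n$ and $a(T'^ny')\le1-N^{-1/2}$ with probability $1-o(1)$, as the law of $y'$ is at most $dm'$. So by \eqref{eq:shear}, with probability close to $1$, the point $T'^ny'$ is within $o(1)$ of $T'^{n+j'}y$ for some bounded $j'$.

Write $\Theta=S\times T\times T'$ and $\Theta_{j,j'}=\Id\times T^j\times T'^{j'}$. We have found a finite set of pairs $(j,j')$, all with $j\geq1$, such that for large $N$, with probability at least $3/4$, the point $\Theta^nw'$ is within $o(1)$ of one of the points $\Theta_{j,j'}\Theta^nw$.

Suppose that all the corresponding measures $(\Theta_{j,j'})_*\rho$ are singular to $\rho$. Choose two disjoint compact sets, one carrying nearly all of $\rho$, and the other nearly all of each $(\Theta_{j,j'})_*\rho$. With probability at least $1/2$, the first contains $\Theta^nw'$ and the second contains every $\Theta_{j,j'}\Theta^nw$. As the two sets are a positive distance apart, this is a contradiction.

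By ergodicity, $\rho$ is therefore invariant under some $\Theta_{j,j'}$ with $j\geq1$. If $j'\neq0$, then $T^j\times T'^{j'}$ is ergodic for $m\times m'$, so $z$ is independent of $(x,y)$. If $j'=0$, then $x$ is independent of $(z,y)$. In both cases $\rho$ is the product.
\end{proof}

\begin{proof}[Proof of the third claim of \cref{thm:main}]
The product of two BCZ maps is ergodic. So the ergodic components of a pairwise independent joining are pairwise independent joinings, and we may assume that the joining is ergodic. By induction on the number $k\geq3$ of maps, any $k-1$ coordinates are independent. Apply \cref{prop:triple} with $Z$ the product of the first $k-2$ systems.
\end{proof}

\section{Applications}\label{sec:applications}

We return to the maps $\BCZ_q$ on the triangles $\mathscr T^q$. Each is continuous almost everywhere, by the formula in \cite[Theorem 2.2]{Taha}.

\subsection{Multiple Mixing, Factors, and Powers}

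\begin{corollary}\label{cor:structure}
For every $q\geq3$, the map $\BCZ_q$ is mixing of all orders. It has no factors other than itself and the one point system, and the only measure preserving maps that commute with it are its powers. Its distinct positive powers are pairwise disjoint.
\end{corollary}

\begin{proof}
Suppose that the differences $n_i-n_j$ tend to infinity in absolute value. By \cref{thm:mixing}, every limit of the joinings $(\BCZ_q^{n_1},\dots,\BCZ_q^{n_k})_*m_q$ is pairwise independent. By \cref{thm:main}, it is the product. This is mixing of all orders, and the argument applies to every BCZ map. The other assertions hold for all weakly mixing maps with minimal self-joinings \cite{Rud,dJR}.
\end{proof}

\subsection{Joint Equidistribution of the $G_q$-Farey Sequences}

Let $A\in G$, $\alpha\in\RR$, and let $\tau$ be large. List by increasing slope the vectors $\mathbf u_0,\mathbf u_1,\dots$ of $A\Lambda_q$ that have width at most $\tau$ and slope at least $\alpha$. Let $x_n\in\mathscr T^q$ represent $s_{1/\tau}h_{\slope(\mathbf u_n)}A\Lambda_q$. Then $x_{n+1}=\BCZ_q(x_n)$, and the roof function at $x_n$ is the normalized slope gap $\tau^2(\slope(\mathbf u_{n+1})-\slope(\mathbf u_n))$. By \cite[Theorems 2.3 and 3.2]{Taha}, for each $c>0$ the points $x_n$, $n<c\tau^2$, equidistribute for $m_q$ as $\tau\to\infty$. We can now couple several such lists by their index.

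\begin{corollary}
Let $q_1,\dots,q_k$ be distinct, and form the points $x^i_n$ from arbitrary fixed data $(q_i,A_i,\alpha_i)$. For each $c>0$, the tuples $(x_n^1,\dots,x_n^k)$, $n<c\tau^2$, equidistribute for $m_{q_1}\times\dots\times m_{q_k}$ as $\tau\to\infty$. In particular, the $n$th slope gaps of the $k$ lists are asymptotically independent.
\end{corollary}

\begin{proof}
Every weak limit of the empirical measures has marginals $m_{q_i}$. The product map is therefore continuous almost everywhere for it, and so preserves it. By \cref{thm:hecke}, the only joining is the product. The roof functions are also continuous almost everywhere, which gives the statement on gaps.
\end{proof}

\subsection{M\"obius Disjointness}

\begin{corollary}
Let $\boldsymbol\mu$ be the M\"obius function. For every $q\geq3$, every $x\in\mathscr T^q$, and every continuous function $f$ on the closure of $\mathscr T^q$,
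\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}\boldsymbol\mu(n)\,f(\BCZ_q^n(x))=0.
\]
\end{corollary}

\begin{proof}
Write $T=\BCZ_q$. If $x$ is periodic or $f$ is constant, this is the prime number theorem in arithmetic progressions. So assume that $x$ is not periodic, and that $f$ is real with $\int f\,dm_q=0$.

The horocycle orbit of $x$ is not closed, so it equidistributes by the theorem of S. G. Dani and J. Smillie \cite{DS}. We apply this to the bounded, almost everywhere continuous functions $\tilde\phi$ from the proof of \cref{lem:rate}, with $\phi$ continuous. It follows that $x$ is generic for $(T,m_q)$. Any limit distribution of the $T^k$-orbit of $x$ is then at most $km_q$ and is $T^k$-invariant, so it equals $m_q$.

For distinct primes $k,l$, every limit distribution of $(T^{kn}x,T^{ln}x)$ is thus a joining of $T^k$ and $T^l$. By \cref{cor:structure}, $\frac1N\sum_{n\le N}f(T^{kn}x)f(T^{ln}x)\to0$. A bounded sequence with this property for all distinct primes $k,l$ is orthogonal to $\boldsymbol\mu$, by the criterion of J. Bourgain, P. Sarnak, and T. Ziegler \cite{BSZ}.
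\end{proof}

\end{document}
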